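\documentclass[letterpaper]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{enumitem}
\setlist[enumerate,1]{label=\textnormal{(\alph*)}}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{claim}{Claim}
\newenvironment{claimproof}{\begin{proof}[Proof of the claim]\renewcommand{\qedsymbol}{$\lrcorner$}}{\end{proof}}

\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\rk}{rk}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Isomorphism of tournaments in time $n^{O(\log\log n)}$}
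\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1983, Babai and Luks showed that isomorphism of $n$-vertex tournaments can be decided in time $n^{O(\log n)}$. Faster algorithms have since been published only for restricted classes of tournaments.

We give a deterministic algorithm that computes the coset of isomorphisms between two arbitrary tournaments in time $n^{O(\log\log n)}$.

The algorithm rests on a structure theorem: in a tournament that is primitive with respect to the Weisfeiler--Leman algorithm, individualizing $O(\log\log n)$ vertices reduces the problem to instances of order $n^{1-\varepsilon}$. The proof is a dichotomy. Either the tournament defines a pseudorandom family of functions, which lets us square the number of color classes with a constant number of individualizations. Or all definable functions behave like sums of linear characters. In that case the arc relation extends canonically to the diagonal, which contradicts antisymmetry.
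\end{abstract}

\paragraph{Statement of AI use.} The results and the text of this paper were produced by an AI system.

\section{Introduction}

For three decades, the $n^{O(\log n)}$ isomorphism test for tournaments by Babai and Luks~\cite{BL} was far faster than anything known for graphs. This is no longer so. Babai~\cite{Babai} gave a quasipolynomial algorithm for all graphs, and Hajiaghayi and JafariRaviz~\cite{HJ} recently brought the running time down to $n^{O(\log n)}$. Raßmann and Schweitzer~\cite{RS} point to two special cases that any further improvement has to overcome: groups given by multiplication tables, and tournaments. For groups, Qiao and Zhang have now found a polynomial-time algorithm (see the account in~\cite{ZWZ}). For tournaments, the published bound is still the one from 1983.

The origin of the exponent $\log n$ is easy to describe. Automorphism groups of tournaments are solvable, so solutions for the parts of an invariant partition can be assembled in polynomial time. To obtain a partition of a regular tournament, one individualizes a vertex. This costs a factor of $n$ and only halves the instance. To do better, one has to show that a few individualized vertices yield much more than one bit of information each.

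Such gains have been obtained under structural assumptions. Grohe and Neuen~\cite{GN} treated bounded twin-width. Raßmann and Schweitzer~\cite{RS} treated bounded VC dimension and bounded chromatic number. Neuen~\cite{NeuenF} then obtained polynomial time for every proper hereditary class. These methods do not speed up the test for highly regular tournaments that look random, such as doubly regular tournaments.

\textbf{Our result.} We prove that isomorphism of arbitrary vertex- and arc-colored tournaments can be decided deterministically in time $n^{O(\log\log n)}$ (Theorem~\ref{thm:main}). The algorithm computes the coset of all isomorphisms, and so also automorphism groups.

We do not obtain polynomial time. There is exactly one step in the proof, Lemma~\ref{lem:growth}, that needs more than a constant number of individualized vertices. The constant in the exponent comes from a compactness argument, and we do not estimate it.

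\textbf{Techniques.} As in~\cite{RS}, we aim at a recursion into instances of order $n^{1-\varepsilon}$. Run the Weisfeiler--Leman algorithm in dimension $k=O(\log\log n)$. The recursion can only get stuck if the tournament is \emph{gapped}: whenever fewer than $k$ vertices are individualized, all color classes are huge, apart from a tiny set of vertices. Most of the paper is devoted to showing that gapped tournaments do not exist.

Suppose first that the tournament defines a \emph{mixing family}. This is a family of functions on the vertices, indexed by tuples of bounded length, whose fourth moments resemble those of independent signs. Given $\mu$ color classes, we restrict a fresh member of the family to each class and apply a canonical contraction with flat entries. The resulting $\mu$ functions look like independent Gaussians. We do this twice and show that the $\mu^2$ products are linearly independent. So $\mu$ classes become $\mu^2$ classes, and after $\log\log n$ rounds the gap is violated.

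Mixing families need not exist in general. In a symplectic space over a small field, $m$ points only produce $2^{O(m)}$ classes, because the available functions are combinations of characters. We show that the absence of mixing families always forces this kind of behavior: every definable function is essentially a combination of few sets that have at most $n^{1+o(1)}$ conjugates each. Such functions can be self-corrected. In particular, the sign of the arc between $z$ and $y$ has a canonical value $\alpha$ at $y=z$. Self-correction respects products, so $\alpha^2\approx1$. It gives the same value for rows and for columns, so $\alpha\approx-\alpha$. This is the desired contradiction.

\textbf{Further related work.} Ponomarenko~\cite{Pon} gave a polynomial-time test for Schurian tournaments, and Schweitzer~\cite{Sch} gave a randomized reduction from isomorphism to asymmetry of tournaments. The same halving argument, with the same logarithm, occurs for antisymmetric schemes in polynomial factoring~\cite{IKS}.

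Several of our tools are borrowed. The algorithmic part follows Luks~\cite{Luks}, Miller~\cite{Miller} and~\cite{APR,BL,GN,RS}, and Lemma~\ref{lem:closure} uses a path-counting argument in the style of Babai and Szegedy~\cite{BS}. Our rank is an instance of Hrushovski's coarse pseudo-finite dimension~\cite{Hru}. The idea that structures with few types are built from linear geometries comes from Cherlin and Hrushovski~\cite{CH}. Lemma~\ref{lem:decomp} resembles the decomposition of interpretable Hilbert spaces by Chevalier and Hrushovski~\cite{ChH}. Lemma~\ref{lem:common} is a definable version of Romashchenko's criterion for extracting mutual information~\cite{Rom}. The self-correction is modeled on Blum, Luby and Rubinfeld~\cite{BLR}. Repeatedly squaring a number of features is reminiscent of the algorithm of Ding and Li for matching random graphs~\cite{DL}. The proof of the structure theorem does not invoke any of these results.

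\section{Preliminaries}

\paragraph{General notation.} Logarithms have base $2$. Tournaments may be vertex- and arc-colored, and $\Iso(T,T')$ is the set of color-preserving isomorphisms. We write $V$ for the vertex set of $T$ and $n=|V|$. The \emph{sign matrix} $S$ has $S(y,z)=1$ and $S(z,y)=-1$ for each arc $yz$, and is zero on the diagonal. Juxtaposition denotes concatenation of tuples, and $\E$ denotes a uniform average.

\paragraph{Types.} Fix $k\geq4$. The $k$-dimensional Weisfeiler--Leman algorithm (see~\cite{CFI}) runs in time $n^{O(k)}$. It assigns to each tuple of at most $k$ vertices an isomorphism-invariant \emph{type}, with the following properties.
\begin{enumerate}
\item The type of a tuple determines the equalities, arcs and colors among its entries, and the type of every tuple formed from its entries.
\item For each type $t$, the number of tuples $b$ such that $ab$ has type $t$ depends only on the type of $a$.
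\end{enumerate}
Tuples $b,b'$ are \emph{conjugate over $a$} if $ab$ and $ab'$ have the same type. Let $N(b\mid a)$ be the number of conjugates of $b$ over $a$. The conjugacy classes of single vertices are the \emph{cells over $a$}. A function, set or matrix is \emph{definable over $a$} if it is invariant under conjugacy over $a$. If $f_a$ is definable over $a$ and $a'$ has the type of $a$, then the same rule defines the \emph{conjugate} $f_{a'}$. We omit ``over $a$'' when $a$ is empty.

By (b), summing over a variable preserves definability. So products of definable matrices are definable. The spectral projections of a definable symmetric matrix are polynomials in that matrix, and are definable too. A subspace is \emph{definable} if its orthogonal projection is.

We call $T$ \emph{homogeneous} if all vertices have the same type. Then $T$ is regular and $n$ is odd. Each type of pairs of distinct vertices, or \emph{pair type}, is then a regular digraph, whose out-degree is its \emph{valency}. We call $T$ \emph{primitive} if in addition all these digraphs are connected.

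\begin{lemma}\label{lem:U}
A homogeneous tournament has a definable real skew-symmetric matrix $U$ with $U^{\top}U=I-J/n$, where $J$ is the all-ones matrix.
\end{lemma}
\begin{proof}
Since $T$ is regular, $S$ annihilates the constant vectors. Modulo $2$, a principal submatrix of $S$ of the even order $n-1$ equals $J-I$, whose square is $I$. So $S$ has rank $n-1$. Let $U$ be $S(-S^2)^{-1/2}$ on the orthogonal complement of the constant vectors, and zero on the constant vectors.
\end{proof}

\paragraph{Isomorphism computation and solvable groups.} A coset is represented by one bijection and generators of a group. Automorphism groups of tournaments have odd order, so they are solvable~\cite{FT}. We use two known facts.

\begin{lemma}[{\cite{Luks,Miller}; see~\cite[Lemmas 2.3 and 4.6]{RS}}]\label{lem:solvable}
The following can be done in polynomial time.
\begin{enumerate}
\item Given two hypergraphs and a solvable coset of bijections between their ground sets, compute the subcoset that maps one hypergraph to the other.
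\item Compute $\Iso(T,T')$, given the following: partitions $\mathcal B,\mathcal B'$ of the vertex sets such that every isomorphism maps $\mathcal B$ to $\mathcal B'$; all cosets $\Iso(T[B],T'[B'])$ with $B\in\mathcal B$ and $B'\in\mathcal B'$; and a solvable coset that contains all bijections $\mathcal B\to\mathcal B'$ induced by isomorphisms.
\end{enumerate}
\end{lemma}

\section{Gapped tournaments}\label{sec:gapped}

\begin{definition}
A homogeneous tournament is \emph{$(k,\delta)$-gapped} if the following hold for the types in dimension $k$.
\begin{enumerate}
\item Every pair type has valency at least $n^{1-\delta}$.
\item For every tuple $a$ of length less than $k$, the cells over $a$ of size less than $n^{1-\delta}$ together contain at most $n^\delta$ vertices.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:structure}
There are constants $\delta>0$, $C$ and $n_0$ such that no tournament of order $n\geq n_0$ is $(\lceil C\log\log n\rceil,\delta)$-gapped.
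\end{theorem}

Suppose that the theorem is false. Then for every $j$ there is a $(k,\delta)$-gapped tournament of order $n\geq j$ with $\delta=1/j$ and $k=\lceil j\log\log n\rceil$. \emph{We fix this sequence of tournaments until the end of Section~\ref{sec:linear}}, where we reach a contradiction.

We also fix a nonprincipal ultrafilter on the indices $j$ and suppress the index. Every object is thus a sequence of objects, and statements and limits are understood along the ultrafilter. We write $x\lesssim y$ for $x\leq n^{o(1)}y$, and \emph{few} means $\lesssim1$. A number $x$ is \emph{negligible} if $|x|\leq n^{-\gamma}$ for a constant $\gamma>0$. Otherwise $|x|\gtrsim1$. We write $x\approx y$ if $x-y$ is negligible.

Unless stated otherwise, tuples have constant length. An estimate that holds for every sequence holds uniformly over any family given by tuples of a fixed length, since we can apply it to the worst member. In particular, a sum of few negligible terms from such a family is negligible.

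\subsection{Rank and independence}

A vertex is \emph{generic over $a$} if its cell over $a$ has size at least $n^{1-\delta}$. The \emph{rank} $\rk(b\mid a)$ of a tuple $b$ is the number of indices $i$ such that $b_i$ is generic over $ab_1\dots b_{i-1}$. This makes sense for all tuples of total length at most $k$. Since $N(b\mid a)$ is a product of cell sizes,
\begin{equation}\label{eq:rank}
\bigl|\log_nN(b\mid a)-\rk(b\mid a)\bigr|\leq\delta|b|.
\end{equation}
For $|b|=2$, this shows that exchanging adjacent entries does not change the rank. So the rank does not depend on the order of the entries. Clearly
\[\rk(bc\mid a)=\rk(b\mid a)+\rk(c\mid ab)\qquad\text{and}\qquad\rk(b\mid ac)\leq\rk(b\mid a).\]
Hence $I(b;c\mid a)\coloneqq\rk(b\mid a)-\rk(b\mid ac)$ behaves like conditional mutual information: it is symmetric and nonnegative, and satisfies the chain rule. If it is zero, then $b$ and $c$ are \emph{independent over $a$}, written $b\perp_ac$. If $\rk(b\mid a)=0$, then $b$ is \emph{algebraic over $a$}.

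We also need to use definable sets as parameters. An \emph{element} is a class of a specified definable equivalence relation on a definable set of tuples of constant length. Tuples of elements are elements. A set or partition definable over $a$ is an element, namely the class of all conjugates of $a$ that define the same object. Two classes of the same relation have the same type if they have representatives of the same type.

Property (b) of types extends to elements: we count classes by counting representatives, weighted by the inverse size of their class. For elements, let $\rk(p\mid q)\coloneqq\lim\log_nN(p\mid q)$. By~\eqref{eq:rank}, this extends the previous definition. If $b$ represents $p$, then $N(p)=N(b)/N(b\mid p)$. The denominator is the size of a set definable over $b$, which is a union of few conjugacy classes. So $\rk(p)$ is an integer, and so is $\rk(p\mid q)=\rk(pq)-\rk(q)$. All the notions and rules above apply to elements. An element of rank one is called \emph{generic over $q$} if it is independent of $q$.

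\begin{lemma}\label{lem:average}
Let $a,b,c$ be elements. Alternatively, let them be tuples of total length at most $k$, with $b$ of constant length. Let $b'$ be a random conjugate of $b$ over $a$.
\begin{enumerate}
\item The probability that $I(b';c\mid a)\geq i$ is $\lesssim n^{-i}$.
\item If $b\perp_ac$ and $h\geq0$ is definable over $ac$, then $h(b)\lesssim\E\,h(b')$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are at most $2n^\delta$ cells over any tuple. So the possible $b'$ fall into few conjugacy classes over $ac$. A class with $I(b';c\mid a)=i$ has probability $n^{-i+o(1)}$. Both statements follow.
\end{proof}

\subsection{Curves and masks}

A \emph{curve} with \emph{base} $e$ is a conjugacy class $Y$ over $e$ of elements that have rank one over $e$. So $|Y|=n^{1+o(1)}$. For example, $V$ is a curve with empty base. \emph{When we work on a fixed curve, definability, conjugacy, rank and independence are all taken over its base.}

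For real functions on $Y$ we use $\ip fg=\E_{y\in Y}f(y)g(y)$ and the corresponding norm $\|f\|$. We call $f$ \emph{bounded} if $\max|f|\lesssim1$, and write $f\approx g$ if $\|f-g\|$ is negligible. Only few points of $Y$ fail to be generic over a given element. So bounded functions that agree at the generic points satisfy $f\approx g$. Conversely, Lemma~\ref{lem:average}(b) shows:
\begin{equation}\label{eq:pointwise}
\text{if $f\approx g$ are definable over $c$ and $z$ is generic over $c$, then $f(z)\approx g(z)$.}
\end{equation}

For a vertex $a$, let $\sigma_a(y)\coloneqq\sqrt n\,U(y,a)$. These functions on $V$ are bounded, because $U$ has zero diagonal and all valencies are $\gtrsim n$. By Lemma~\ref{lem:U},
\begin{equation}\label{eq:sigma}
\E_a\,\sigma_a(y)\sigma_a(y')=[y=y']-\tfrac1n
\qquad\text{and}\qquad
\E_a\ip{\sigma_a}g^2\leq\tfrac1n\|g\|^2\ \text{ for all $g$.}
\end{equation}
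We need similar functions on every curve. A \emph{mask with parameter $t$} is a bounded function $\theta$, definable over $t$, such that $\ip\theta g\approx0$ for every bounded $g$ that is definable over an element independent of $t$.

\begin{lemma}\label{lem:mask}
Let $Y$ be a curve and $z\in Y$.
\begin{enumerate}
\item There are a tuple $e'\perp z$ and a relation $\Gamma\subseteq Y\times V$ definable over $e'$ such that $|\Gamma|\gtrsim n$, all degrees of $\Gamma$ are $\lesssim1$, and $z$ has a neighbor.
\item Let $\Gamma\subseteq Y\times V$ be definable over $e'$ with all degrees $\lesssim1$, and let $a$ be a vertex generic over $e'$. Then $\theta(p)=\sum_{y:(p,y)\in\Gamma}\sigma_a(y)$ is a mask with parameter $e'a$.
\item Given few elements $x_i$, there is a mask $\theta$ with $|\theta(z)|\gtrsim1$ whose parameter is independent of each $zx_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
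(a) Let $v_1\dots v_m$ represent $z$, and let $i$ be least such that $z$ is algebraic over $v_1\dots v_i$. Put $e'=v_1\dots v_{i-1}$. Then $e'\perp z$ and $I(z;v_i\mid e')=1$. So over $e'$, each of $z$ and $v_i$ is algebraic over the other. Let $\Gamma$ be the set of conjugates of $(z,v_i)$ over $e'$.

(b) Let $g$ be bounded and definable over $c\perp e'a$. Then $\ip\theta g=\ip{\sigma_a}{\tilde g}$ for a bounded function $\tilde g$ on $V$ that is definable over $e'c$. Since $a$ is generic over $e'c$, this is $\lesssim n^{-1/2}$ in absolute value by~\eqref{eq:sigma} and Lemma~\ref{lem:average}(b).

(c) Take $\Gamma$ from (a). If $z$ has $m$ neighbors, then $\E_a\theta(z)^2=m-m^2/n$. So $\theta(z)^2\geq\frac12$ for some $a$ generic over $e'z$, and $e'a\perp z$. Now replace $e'a$ by a random conjugate over $z$ and apply Lemma~\ref{lem:average}(a).
\end{proof}

\section{Mixing families and the number of cells}

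In this section we show that pseudorandom functions destroy the gap. We write $|\cdot|_2$ for the unnormalized Euclidean norm of a vector, or of the entries of a matrix.

\begin{definition}
A \emph{mixing family} consists of the conjugates $f_c$ of a bounded function on $V$, definable over a tuple $c$ of constant length, such that $\|f_c\|\gtrsim1$ and
\[\E_c\Bigl(\sum_{y\neq y'}B(y,y')f_c(y)f_c(y')\Bigr)^2\lesssim|B|_2^2\]
uniformly for all real matrices $B$.
\end{definition}

\begin{lemma}\label{lem:growth}
There is no mixing family.
\end{lemma}
\begin{proof}
Suppose that $(f_c)$ is a mixing family with $|c|=r$. By homogeneity, $\E_cf_c(y)^2\gtrsim1$ for every vertex $y$. In this proof the tuples $e$ and $a$ may be long. All factors $n^{o(1)}$ depend only on $\delta$, $r$ and the family, and not on $e$, $a$ or $i$.

\begin{claim}
Let $0\leq i\leq\log\log n+1$, let $|e|\leq k/2-(2r+1)i$, and let $X$ be a cell of generic vertices over $e$. Then there is a tuple $a\perp e$ with $|a|\leq2ri+1$ such that at least $2^{2^i}$ cells over $a$ contain a vertex of $X$ that is generic over $ea$.
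\end{claim}

Since $k/\log\log n\to\infty$, all tuples below are shorter than $k$. For the same reason we can take $i=\lceil\log\log n\rceil$, $X=V$ and $e$ empty. The claim then gives at least $n$ cells over $a$, although there are at most $2n^\delta$. So it remains to prove the claim.

For $i=0$, take any $a\in X$. As $T[X]$ is regular, $a$ has $(|X|-1)/2$ out-neighbors and as many in-neighbors in $X$. Both sets contain generic vertices.

Now assume the claim for $i$, and put $\mu=2^{2^i}$. Let $e$ and $X$ be given for $i+1$. We make the following choices in order.
\begin{itemize}
\item Take $x\in X$.
\item Take $y$ generic over $ex$ with $U(x,y)^2\geq\frac1{2n}$. This is possible because $\sum_yU(x,y)^2=1-\frac1n$ and each term is $\lesssim\frac1n$.
\item Take parameters $c\perp exy$ and $c'\perp exyc$ of the family with $|f_c(y)|,|f_{c'}(y)|\gtrsim1$.
\end{itemize}
Apply the induction hypothesis to the cell $Y$ of $y$ over $excc'$. We obtain $a\perp excc'$ and distinct cells $X_1,\dots,X_\mu$ over $a$ with $|X_s\cap Y|\gtrsim n$ for all $s$. In particular $\mu\lesssim1$. Note that $e,x,c,c',a$ are mutually independent. For $v\in V$, put
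\[\varphi_s(v)=\sum_{u\in X_s}U(v,u)f_c(u)
\qquad\text{and}\qquad
m_s(v)=\sum_{u\in X_s}U(v,u)^2f_c(u)^2,\]
and define $\varphi'_s$ and $m'_s$ in the same way from $c'$. The functions $m_s$ and $m'_s$ are bounded. The terms with $u\in Y$ show that $m_s(x),m'_s(x)\gtrsim1$.

Let $w$ be a function definable over a tuple $d$ with $c\perp ad$. Then
\begin{equation}\label{eq:key}
\Bigl|\sum_vw(v)\varphi_s(v)\varphi_t(v)-[s=t]\sum_vw(v)m_s(v)\Bigr|\lesssim|w|_2.
\end{equation}
Indeed, the first sum is $f_c^\top Bf_c$, where $B$ is the $X_s\times X_t$ block of $U^\top\operatorname{diag}(w)U$. As $U$ is a contraction, $|B|_2\leq|w|_2$. The diagonal of $B$ contributes exactly the second term. The rest is bounded by the mixing property and Lemma~\ref{lem:average}(b). The same estimate holds for $c'$.

If we apply the mixing property with $w=1_{\{v\}}$, we see that $\varphi_s(v)^4$ has average $\lesssim1$ over all parameters $c$ of the family. By Lemma~\ref{lem:average}(b), our choices satisfy
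\begin{equation}\label{eq:fourth}
\sum_v\varphi_s(v)^4\lesssim n
\qquad\text{and}\qquad
\sum_v\varphi'_s(v)^4\lesssim n.
\end{equation}
We use~\eqref{eq:key} for $c$ with $w=1_X\varphi'_{s'}\varphi'_{t'}$, and then for $c'$ with $w=1_Xm_s$. In both cases $|w|_2\lesssim\sqrt n$. This gives
\begin{equation}\label{eq:gram}
\Bigl|\sum_{v\in X}(\varphi_s\varphi'_{s'})(v)\,(\varphi_t\varphi'_{t'})(v)
-[s=t][s'=t']\sum_{v\in X}m_s(v)m'_{s'}(v)\Bigr|\lesssim\sqrt n.
\end{equation}
The last sum is $\gtrsim n$, because it includes the cell of $x$ over $eacc'$.

We check that the non-generic vertices do not matter in~\eqref{eq:gram}. If $v$ is generic over $ac$, then $|\varphi_s(v)|\lesssim1$ by~\eqref{eq:fourth}. Likewise $|\varphi'_s(v)|\lesssim1$ if $v$ is generic over $ac'$. Otherwise $v$ is algebraic over $a$, since $c\perp_ac'$. Then $c\perp av$, and~\eqref{eq:key} with $w=1_{\{v\}}$ gives $|\varphi_s(v)|\lesssim1$. In every case one factor is $\lesssim1$, so $|\varphi_s(v)\varphi'_{s'}(v)|\lesssim n^{1/4}$ by~\eqref{eq:fourth}. Hence~\eqref{eq:gram} remains true for the set $X^\circ$ of vertices in $X$ that are generic over $eacc'$.

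On $X^\circ$, the $\mu^2$ functions $\varphi_s\varphi'_{s'}$ therefore have a Gram matrix with diagonal entries $\gtrsim n$ and all other entries $\lesssim\sqrt n$ in absolute value. As $\mu\lesssim1$, they are linearly independent. They are constant on the cells over $acc'$. So at least $\mu^2$ of these cells meet $X^\circ$, and $acc'$ is the required tuple.
\end{proof}

The following consequence is all that we use later. It says that every function correlates with very many of its conjugates.

\begin{corollary}\label{cor:correlation}
Let $Y$ be a curve and let $f_c$ be a bounded function on $Y$, definable over $c$, with $\|f_c\|\gtrsim1$. Then $c$ has a conjugate $c'$ with $I(c;c')\leq1$ and $|\ip{f_c}{f_{c'}}|\gtrsim1$.
\end{corollary}
\begin{proof}
Suppose not. In this proof we display the base $e$ of $Y$. We first show:
\begin{equation}\label{eq:uncorrelated}
\text{if $g$ is bounded and definable over $ex$, and $I(c;x\mid e)\leq1$, then $\ip{f_c}g\approx0$.}
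\end{equation}
Let $\bar f$ be the average of $f_{c'}$ over the conjugates $c'$ of $c$ over $ex$. Then $\ip{f_c}g=\ip{\bar f}g$ and $\|\bar f\|^2=\E_{c'}\ip{f_c}{f_{c'}}$. All but a negligible fraction of these $c'$ satisfy $c'\perp_{ex}c$, and hence $I(c;c'\mid e)\leq I(c;x\mid e)\leq1$. So $\bar f\approx0$, which proves~\eqref{eq:uncorrelated}.

Take $e'$ and $\Gamma$ from Lemma~\ref{lem:mask}(a). For conjugates $c_1,c_2$ of $c$ over $e$ and a vertex $a$, consider the bounded function
\[F(y)=\sigma_a(y)\sum_{p:(p,y)\in\Gamma}f_{c_1}(p)f_{c_2}(p)\]
on $V$. Averaging over $c_1,c_2,a$ gives $\E F(y)^2=(1-\frac1n)\sum_{p,p'}\bigl(\E_cf_c(p)f_c(p')\bigr)^2$, where $p,p'$ range over the neighbors of $y$. A term with $p=p'$ equals $\|f_c\|^4$. So we can fix $c_1,c_2$ and a vertex $a$ generic over $e$ such that $\|F\|\gtrsim1$ and $e',c_1,c_2,a$ are mutually independent over $e$. Let $d$ be a tuple of vertices representing $ee'c_1c_2a$, and write $F=F_d$.

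Let $d'$ be a conjugate of $d$ over the empty tuple. If $I(d;d')=0$, then $a$ is generic over $ee'c_1c_2d'$. By~\eqref{eq:sigma}, we get $|\ip{F_d}{F_{d'}}|\lesssim n^{-1/2}$. If $I(d;d')=1$, then $I(c_1;e'c_2ad'\mid e)\leq1$. Moreover $\ip{F_d}{F_{d'}}=\ip{f_{c_1}}g$ for a bounded $g$ definable over $ee'c_2ad'$. This is negligible by~\eqref{eq:uncorrelated}. By Lemma~\ref{lem:average}(a), there is therefore a constant $\gamma>0$ with
\[n^{-1-\gamma}\geq\E_{d,d'}\ip{F_d}{F_{d'}}^4=n^{-4}\sum_{y\in V^4}\beta(y)^2,
\qquad\text{where }\beta(y)=\E_d\prod_{i=1}^4F_d(y_i).\]
The function $\beta$ is definable. So $|\beta(y)|\lesssim n^{-\gamma/2}$ for every quadruple $y$ of rank at least $3$.

Put $t=\lceil8/\gamma\rceil$, and consider $F_{d_1}\cdots F_{d_t}$ for independently sampled conjugates $d_i$ of $d$. Its fourth moments are $\beta^t$. View $\beta^t$ as a symmetric matrix whose rows and columns are indexed by pairs of distinct vertices. Such a pair has rank $2$, since all valencies are large. So each row has only few entries that belong to quadruples of rank $2$. These entries are $\lesssim1$, and all others are at most $n^{-3}$ in absolute value. Hence the matrix has operator norm $\lesssim1$, which is the mixing inequality.

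Finally, $\E\|F_{d_1}\cdots F_{d_t}\|^2=\|F\|^{2t}\gtrsim1$ by homogeneity. So there is a type of mutually independent $d_1,\dots,d_t$ for which the product has norm $\gtrsim1$. This type has probability $\gtrsim1$, so restricting to it preserves the mixing inequality. This contradicts Lemma~\ref{lem:growth}.
\end{proof}

\section{The linear structure of gapped tournaments}\label{sec:linear}

We now turn Corollary~\ref{cor:correlation} into a substitute for Fourier expansion. Up to and including Lemma~\ref{lem:specialize}, we work on an arbitrary curve $Y$.

\subsection{Small subspaces}

\begin{lemma}\label{lem:dimension}
Let $W\leq\R^Y$ be definable over $u$. If $\dim W\leq\sqrt n$, then $\dim W\lesssim1$.
\end{lemma}
\begin{proof}
Suppose not. The set $Y$ consists of few conjugacy classes over $u$. So the restriction of $W$ to one of them has dimension $d$ with $n^\gamma\leq d\leq\sqrt n$, for a constant $\gamma>0$. This class is a curve over the base extended by $u$. We may therefore assume that $W$ is definable over the base and has dimension $d$.

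Let $\kappa$ be the kernel of the projection onto $W$, so that $g$ is projected to $\E_b\,\kappa(\cdot,b)g(b)$. Then
\[\kappa(y,y)=d,\qquad|\kappa|\leq d,\qquad\E_b\,\kappa(y,b)\kappa(b,y')=\kappa(y,y').\]
In particular $|\kappa(y,b)|\lesssim\sqrt d$ if $y\perp b$. Let $f_b(y)=\kappa(y,b)/\sqrt d$ if $y\perp b$, and $f_b(y)=0$ otherwise. Then $f_b$ is bounded and $f_b\approx\kappa(\cdot,b)/\sqrt d\in W$.

Put $\rho(y,y')=\E_bf_b(y)f_b(y')$. This function is bounded, and $\rho(y,y)\approx1$. If $y\perp y'$, then no $b$ is algebraic over both of them. So $|\rho(y,y')-\kappa(y,y')/d|\lesssim\sqrt d/n$, and hence $|\rho(y,y')|\lesssim d^{-1/2}$. For random $b,b'\in Y$, the second-moment operator of the function $f_bf_{b'}$ has kernel $\rho^2$. Its trace is $\approx1$, and its Hilbert--Schmidt norm is $(\E\rho^4)^{1/2}\lesssim1/d$. By Cauchy--Schwarz, every orthogonal projection $\Pi$ of rank at most $d$ satisfies
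\begin{equation}\label{eq:projection}
\E_{b,b'}\|\Pi(f_bf_{b'})\|^2\lesssim d^{-1/2}.
\end{equation}

Fix $b\perp b'$ with $\|f_bf_{b'}\|\gtrsim1$. Corollary~\ref{cor:correlation} gives a conjugate $cc'$ of $bb'$ with $I(bb';cc')\leq1$ and $|\ip{f_bf_{b'}}{f_cf_{c'}}|\gtrsim1$. As $\rk(cc')=2$, one of $c$ and $c'$ is independent of $bb'$, say $c$. Let $\Pi$ be the projection onto $f_cW$, which is definable over $c$. Then $\|\Pi(f_bf_{b'})\|\gtrsim1$. This contradicts~\eqref{eq:projection} and Lemma~\ref{lem:average}(b).
\end{proof}

Consider two subspaces of dimension at most $\sqrt n$ that are definable over $u$. Their sum is definable over $u$, and so is the span of their pointwise products. (These are the ranges of the sum and of the entrywise product of the projections.) By Lemma~\ref{lem:dimension}, both have dimension $\lesssim1$. Hence there is a unique largest such subspace $F_u$, and it is closed under products. It contains all functions definable over $u$.

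So $F_u$ consists of the functions that are constant on the parts of a partition of $Y$ into few parts. We call these parts the \emph{$u$-classes}, and write $Q_u$ for the orthogonal projection onto $F_u$. For empty $u$ we write $F_0$ and $Q_0$. We record three immediate facts.
\begin{itemize}
\item $Q_u$ averages over the $u$-classes, so it maps bounded functions to bounded functions.
\item Each $u$-class is an element algebraic over $u$. So the $u$-class of a point generic over $u$ has size $\gtrsim n$.
\item If $p$ is algebraic over $u$, then $F_p\subseteq F_u$, because the conjugates of $F_p$ over $u$ span a space of dimension $\lesssim1$.
\end{itemize}

\begin{lemma}\label{lem:independence}
If $c\perp_uc'$, and $f\in F_{uc}$ and $g\in F_{uc'}$ are bounded, then $\ip fg\approx\ip{Q_uf}{Q_ug}$.
\end{lemma}
\begin{proof}
By linearity we may take $f$ and $g$ to be indicators of classes. Adding these classes to $c$ and $c'$, we may assume that $f=f_c$ is definable over $uc$ and $g$ over $uc'$. Subtracting $Q_uf$, we may also assume $Q_uf=0$.

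Consider the operator $h\mapsto\E_c\ip{f_c}hf_c$, averaged over the conjugates of $c$ over $u$. It is definable over $u$ and positive semidefinite, has trace $\lesssim1$, and vanishes on $F_u$. By the maximality of $F_u$, each nonzero eigenvalue has multiplicity more than $\sqrt n$. So $\E_c\ip{f_c}g^2\lesssim n^{-1/2}$, and Lemma~\ref{lem:average}(b) finishes the proof.
\end{proof}

\subsection{Decomposing functions}

If three lines in a projective space meet pairwise and are not coplanar, then they have a common point. We need an abstract version of this fact.

\begin{lemma}\label{lem:common}
Let $a,b,c$ be elements with $I(a;b)=1$, $a\perp_cb$, $a\perp_bc$ and $b\perp_ac$. Then there is an element $p$ of rank one that is algebraic over $a$ and algebraic over $b$. It is the class of $(a,b)$ under an equivalence relation that depends only on the type of $abc$.
\end{lemma}
\begin{proof}
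The assumptions give $I(c;a)=I(c;b)=I(c;ab)=1$. By a \emph{pair} we mean a conjugate of $ab$. A \emph{third} of a pair $d$ is an element $u$ such that $du$ is conjugate to $abc$. Let $d_1,\dots,d_m$ be pairs, not necessarily distinct. Call thirds $u_i$ of $d_i$ \emph{free} if each $u_i$ is independent, over $d_i$, of all the other pairs and thirds together. Free thirds can be chosen one after the other. For free thirds we have $I(u_i;u_j)\leq1$ for $i\neq j$, and the following two properties.

\emph{(i) If $I(u_1;u_2)=I(u_2;u_3)=1$, then $I(u_1;u_3)=1$.} Indeed, $I(u_2;u_1u_3)\leq I(u_2;d_2)=1$. So $u_2\perp_{u_1}u_3$, which gives $I(u_1;u_3)\geq I(u_2;u_3)$.

\emph{(ii) If $d_1=d_2$, then $I(u_1;u_2)=1$.} Say $d_1=ab$. We have
\[\rk(u_1u_2\mid a)\leq\rk(u_1\mid a)+\rk(u_2\mid a)=\rk(u_1\mid ab)+\rk(u_2\mid ab)=\rk(u_1u_2\mid ab).\]
So $u_1u_2\perp_ab$, and likewise $u_1u_2\perp_ba$. It follows that $I(u_1u_2;ab)=I(u_1u_2;b)\leq I(a;b)=1$. But $I(u_1u_2;ab)=2-I(u_1;u_2)$.

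Write $d\sim d'$ if $I(u;u')=1$ for free thirds $u,u'$ of $d,d'$. This does not depend on the choice of thirds. Indeed, given two choices, take a further choice that is free together with each of them, and apply (i) and (ii). By (i) and (ii) again, $\sim$ is a definable equivalence relation. Let $p$ be the class of $d=ab$.

If $d\sim d'$, then $I(d;d')\geq I(u;u')=1$. Taking for $d'$ a conjugate of $d$ over $p$ with $d'\perp_pd$, we get $\rk(p)\geq1$.

Let $b'$ be a conjugate of $b$ over $ac$ with $b'\perp_{ac}b$. Then $b,b',c$ are mutually independent over $a$, and $c$ is a third of both $d$ and $d'=ab'$. Take a third $u'$ of $d'$ with $u'\perp_{d'}bc$. Then $c,u'$ are free as thirds of $d',d'$, and also as thirds of $d,d'$. So $d\sim d'$ by (ii). Thus $p$ is determined by $ab$ and also by $ab'$, which gives $\rk(p\mid a)\leq I(b;b'\mid a)=0$. By symmetry, $p$ is algebraic over $b$. Finally, $\rk(p)\leq I(a;b)=1$.
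\end{proof}

A \emph{factor} of $Y$ is the partition into $p$-classes for an element $p$ of rank one with $F_p\neq F_0$. This partition is an element determined by $p$. It has rank one, since otherwise $F_p\subseteq F_0$. So it defines the same space $F_p$, and we identify it with $p$. Distinct factors are independent, since otherwise each would be algebraic over the other and their spaces would agree.

Let $R_p\coloneqq Q_p-Q_0$. By Lemma~\ref{lem:independence}, bounded functions in the ranges of $R_p$ and $R_q$ have negligible inner product if $p$ and $q$ are distinct factors. Factors play the role of characters.

\begin{lemma}\label{lem:decomp}
For every element $w$ there is a set $P(w)$ of few factors, definable over $w$, with the following property. Every bounded function $f$ definable over $w$ satisfies
\[f\approx Q_0f+\sum_{p\in P(w)}R_pf.\]
\end{lemma}
\begin{proof}
Consider all triples $ww'w''$ of conjugates of $w$ that satisfy the assumptions of Lemma~\ref{lem:common}, and let $P(w)$ be the set of factors given by the resulting elements. There are few types of such triples. Each type yields one conjugacy class of elements algebraic over $w$. So $P(w)$ has few members.

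Let $h_w=f-Q_0f-\sum_{p\in P(w)}R_pf$. This function is bounded and definable over $w$. We have $Q_0h_w=0$, and by near-orthogonality $Q_ph_w\approx0$ for all $p\in P(w)$. Suppose that $\|h_w\|\gtrsim1$.

By Corollary~\ref{cor:correlation}, there is a conjugate $w_1$ with $I(w;w_1)\leq1$ and $|\ip{h_w}{h_{w_1}}|\gtrsim1$. So the average of the conjugates of $h_{w_1}$ over $w$ has norm $\gtrsim1$. Hence $w_1$ has a conjugate $w_2$ over $w$ with $w_1\perp_ww_2$ and $|\ip{h_{w_1}}{h_{w_2}}|\gtrsim1$. By Lemma~\ref{lem:independence}, $w_1$ and $w_2$ are not independent. Therefore
\[1\leq I(w_1;w_2)\leq I(w_1;w_2w)=I(w_1;w)\leq1.\]
So $I(w_1;w_2)=1$ and $w_1\perp_{w_2}w$, and by symmetry $w_2\perp_{w_1}w$.

Lemma~\ref{lem:common} gives an element $p$ of rank one that is algebraic over each of $w_1$ and $w_2$. Then $w_1\perp_pw_2$, so $\|Q_ph_{w_1}\|\gtrsim1$ by Lemma~\ref{lem:independence}. But either $F_p=F_0$ or $p$ gives a factor in $P(w_1)$. This is a contradiction.
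\end{proof}

Multiplying by a mask moves all factors away from the original parameter.

\begin{corollary}\label{cor:shift}
Let $g$ be bounded and definable over $w$, and let $\theta$ be a mask with parameter $t\perp w$. Then
\[g\theta\approx\sum_B\lambda_B1_B,\]
where $B$ ranges over few subsets of $Y$ and $|\lambda_B|\lesssim1$. The family of sets and the coefficients are definable over $wt$. Each $B$ has rank at most one, is algebraic over $wt$, and satisfies $B\perp wx$ for every $x$ with $t\perp wx$.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:decomp} to $g\theta$. If $A$ is a $w$-class, then $t\perp wA$, so $\ip\theta{g1_A}\approx0$. Since $Q_w(g\theta)$ is bounded, it follows that $Q_w(g\theta)\approx0$. So we may drop the term $Q_0(g\theta)$ and the terms of all factors algebraic over $w$. The remaining factors are independent of $w$. Expand their terms into indicators of classes $B$. If $t\perp wx$, then $B\perp_wx$. Together with $B\perp w$, this gives $B\perp wx$.
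\end{proof}

\subsection{Extending the arc relation to the diagonal}

Let $z\in Y$. A function is \emph{regular at $z$} if it is a sum of few products, each of a constant number of functions that are bounded and definable over an element over which $z$ is generic. All bounds are required to be uniform over the terms. Note that $z$ need not be generic over the parameters of these functions taken together. Nevertheless, \eqref{eq:pointwise} extends to this situation.

\begin{lemma}\label{lem:specialize}
If $h$ is regular at $z$ and $h\approx0$, then $h(z)\approx0$.
\end{lemma}
\begin{proof}
We use induction on the number $m$ of functions in each product.

Let $m=1$. Replace each term by its expansion from Lemma~\ref{lem:decomp}. By~\eqref{eq:pointwise}, this changes the value at $z$ only negligibly. Collecting terms gives $h_0+\sum_ph_p$. Here $p$ ranges over few distinct factors, and $z$ is generic over each of them. The summands are bounded, $h_0\in F_0$, and $h_p$ is in the range of $R_p$. So the summands are pairwise almost orthogonal, and each of them has negligible norm. Each is constant on a class of size $\gtrsim n$ that contains $z$, so it is negligible at $z$.

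Let $m\geq2$. By Lemma~\ref{lem:mask}(c), we can choose a mask $\theta$ with $|\theta(z)|\gtrsim1$ such that, for each term, its parameter $t$ is independent of $z$ together with all parameters of that term. Consider a term $g_1g_2\cdots g_m$ with parameters $c_1,\dots,c_m$. Write $g_1\theta\approx\sum_B\lambda_B1_B$ by Corollary~\ref{cor:shift}. This also holds at $z$, since $z$ is generic over $c_1t$. Each $B$ is independent of $c_1c_2z$, so $z$ is generic over $Bc_2$. Thus $1_Bg_2$ counts as a single function.

So $h\theta$ agrees, up to negligible errors in norm and at $z$, with a regular function that has $m-1$ functions in each product. By induction $h(z)\theta(z)\approx0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Fix distinct vertices $z$ and $a$ with $|\sigma_a(z)|\gtrsim1$. They are independent. Apply Corollary~\ref{cor:shift} on the curve $V$ to the row $S(z,\cdot)$ and the mask $\sigma_a$. For every conjugate $yb$ of $za$, we obtain
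\begin{equation}\label{eq:H}
S(y,\cdot)\,\sigma_b\approx H_{yb}\coloneqq\sum_B\lambda(y,b,B)\,1_B .
\end{equation}
The self-corrected value of the row at the diagonal is
\[\alpha\coloneqq H_{za}(z)/\sigma_a(z).\]
The function $H_{za}^2-\sigma_a^2$ is regular at $z$ and has negligible norm. So Lemma~\ref{lem:specialize} gives $\alpha^2\approx1$. We show that also $\alpha\approx-\alpha$.

Let $a'$ be a conjugate of $a$ over $z$ with $a'\perp_za$. Then $z,a,a'$ are mutually independent. Let $X$ be the cell of $z$ over $a$, viewed as a curve with base $a$. Define $L$ on $X$ by
\[L(y)\coloneqq H_{ya}(z)\,\sigma_{a'}(y).\]

\begin{claim}
There is a function $L'$ on $X$, regular at $z$, with $L\approx L'$ and $L(z)\approx L'(z)$.
\end{claim}
\begin{claimproof}
The triples $(y,a,B)$ that occur in~\eqref{eq:H} have few types, and $\lambda$ is constant on each type. So it suffices to treat the contribution of one type. Let $Y$ be the set of pairs $(y,B)$ such that $(y,a,B)$ has this type. Since $B$ is algebraic over $ya$, the set $Y$ is a curve with base $a$, and the projection $\pi\colon Y\to X$ has fibers of size $\lesssim1$. Put
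\[g(y,B)=1_B(z)\qquad\text{and}\qquad\theta(y,B)=\sigma_{a'}(y).\]
Up to the coefficient $\lambda$, the contribution to $L$ is $\pi_*(g\theta)$, where $\pi_*$ sums over the fibers.

By Lemma~\ref{lem:mask}(b), $\theta$ is a mask on $Y$. Corollary~\ref{cor:shift} gives $g\theta\approx G$, where $G$ is a combination of indicators of sets $C\subseteq Y$ with $C\perp_az$. Then $\pi_*G$ is regular at $z$, and $\pi_*G\approx\pi_*(g\theta)$. It remains to prove that
\begin{equation}\label{eq:fiber}
G(\tilde z)\approx g(\tilde z)\theta(\tilde z)\qquad\text{for every }\tilde z=(z,B_0)\in Y.
\end{equation}
Over $a$, each of $z$ and $\tilde z$ is algebraic over the other. So $G$ and $\theta$ are regular at $\tilde z$.

Suppose first that $B_0$ is algebraic over $a$. Then $g$ is a sum of few functions of the form $(y,B)\mapsto[B=B_1]$ with $B_1$ algebraic over $a$. So $g$ is regular at $\tilde z$, and~\eqref{eq:fiber} follows from Lemma~\ref{lem:specialize}.

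Otherwise $B_0$ has rank one, and $z$ is algebraic over $aB_0$. The conjugates of $B_0$ then form a curve $Y'$ with empty base, and the map $Y\to Y'$ given by $(y,B)\mapsto B$ has fibers of size $\lesssim1$. The function $g$ is pulled back from a function on $Y'$ that is definable over $z$. We use the same names for functions on $Y'$ and their pullbacks.

Choose a mask $\theta'$ on $Y'$ with $|\theta'(B_0)|\gtrsim1$ and parameter $t\perp B_0za$. Corollary~\ref{cor:shift} on $Y'$ gives $g\theta'\approx G'$, where $G'$ is a combination of indicators of sets that are independent of $za$. We have $B_0\perp z$ by the choice of~\eqref{eq:H}. So $B_0$ is generic over $zt$, and~\eqref{eq:pointwise} gives $G'(\tilde z)\approx g(\tilde z)\theta'(\tilde z)$.

On $Y$, both $G'$ and $\theta'$ are regular at $\tilde z$. Also $G\theta'\approx g\theta\theta'\approx G'\theta$. By Lemma~\ref{lem:specialize},
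\[G(\tilde z)\theta'(\tilde z)\approx G'(\tilde z)\theta(\tilde z)\approx g(\tilde z)\theta(\tilde z)\theta'(\tilde z).\]
Dividing by $\theta'(\tilde z)$ proves~\eqref{eq:fiber}.
\end{claimproof}

Let $y\in X$ be generic over $az$. Then $z$ is generic over $ya$, so $H_{ya}(z)\approx S(y,z)\sigma_a(z)$ by~\eqref{eq:H} and~\eqref{eq:pointwise}. Since $S(y,z)=-S(z,y)$, we get on $X$
\[L'\approx L\approx-\sigma_a(z)\,S(z,\cdot)\,\sigma_{a'}\approx-\sigma_a(z)\,H_{za'}.\]
The sets occurring in $H_{za'}$ are independent of $za$. So the right-hand side is regular at $z$ on $X$, and Lemma~\ref{lem:specialize} lets us evaluate both sides at $z$:
\[H_{za}(z)\,\sigma_{a'}(z)=L(z)\approx L'(z)\approx-\sigma_a(z)\,H_{za'}(z).\]
As $za$ and $za'$ are conjugate, this says $\alpha\,\sigma_a(z)^2\approx-\alpha\,\sigma_a(z)^2$. Hence $\alpha\approx0$, which contradicts $\alpha^2\approx1$. So the sequence of tournaments fixed in Section~\ref{sec:gapped} does not exist.
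\end{proof}

\section{Computing isomorphisms of tournaments}

We return to single tournaments and drop the asymptotic conventions. Theorem~\ref{thm:structure} only provides a moderately large set of vertices in small cells. We first show that, in a primitive tournament, such a set controls all other vertices.

\subsection{Closures}

Let $R\subseteq V$. Two vertices outside $R$ are \emph{twins over $R$} if, for every $v\in R$, their arcs with $v$ have the same direction and color. The \emph{$s$-closure} of a set $R_0$ is the limit of the sequence $R_0\subseteq R_1\subseteq\cdots$, where $R_{i+1}$ is obtained from $R_i$ by adding all twin classes over $R_i$ of size at most $s$.

\begin{lemma}\label{lem:closure}
Let $T$ be primitive, with arcs colored by their types, and let $K=n/s$.
\begin{enumerate}
\item If some pair type has valency at most $s$, then the $s$-closure of every nonempty set is $V$.
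\item Otherwise, every $s$-closure either equals $V$ or has fewer than $3K^4$ vertices.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $R$ be a nonempty $s$-closure with $R\neq V$. Every twin class over $R$ has more than $s$ vertices.

(a) Every pair type is regular and connected, so it is strongly connected. It therefore contains a pair $(v,w)$ with $v\in R$ and $w\notin R$. The size of the twin class of $w$ is at most the valency of this type. So all valencies exceed $s$.

(b) There are at most $K$ twin classes and at most $K$ pair types. Let $U$ be the matrix from Lemma~\ref{lem:U}. Its submatrix with rows $R$ and columns $V\setminus R$ has at most $K$ distinct columns and operator norm at most $1$. So the squares of its entries sum to at most $K$.

Each row of $U$ has squared norm at least $\frac12$. Hence some pair type, of valency $m$ say, carries an entry $u$ with $mu^2\geq\frac1{2K}$. Let $G$ be the undirected graph underlying this type. It has $nm$ edges, and at most $K/u^2\leq2K^2m$ of them leave $R$.

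The graph $G$ is connected and has minimum degree more than $s$, so its diameter is at most $3K$. For each unordered pair of vertices, spread one unit of flow evenly over the shortest paths between them. The load on an edge is a definable function of its endpoints. So all edges have the same load, which is at most $\frac{n^2}2\cdot\frac{3K}{nm}$. Counting the flow across the cut gives $|R|(n-|R|)\leq3K^3n$. As $n-|R|>n/K$, we get $|R|<3K^4$.
\end{proof}

\begin{lemma}\label{lem:closure-iso}
Let $T$ and $T'$ be colored tournaments of order $n$. Let $R_0$ be the union of the vertex color classes of $T$ of size at most $s$, and suppose that its $s$-closure is $V$. Then computing $\Iso(T,T')$ reduces in polynomial time to at most $n^2$ instances of order at most $s$.
\end{lemma}
\begin{proof}
Compute the sequences $(R_i)$ and $(R'_i)$ in both tournaments. If their sizes differ, there is no isomorphism. Color each vertex additionally by the step in which it enters. We compute $\Iso(T[R_i],T'[R'_i])$ for increasing $i$, and stop if one of these cosets is empty.

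For $i=0$, solve the instances given by corresponding color classes and apply Lemma~\ref{lem:solvable}(b).

For the step from $i$ to $i+1$, let $\Sigma$ be the set of pairs of a direction and an arc color. A twin class over $R_i$ is determined by a subset of $R_i\times\Sigma$. So the twin classes added in this step form a hypergraph on $R_i\times\Sigma$, and likewise in $T'$. By Lemma~\ref{lem:solvable}(a), we can compute the subcoset of $\Iso(T[R_i],T'[R'_i])$ that maps the first hypergraph to the second. It induces a solvable coset of bijections between the added classes, and this coset contains every bijection induced by an isomorphism $T[R_{i+1}]\to T'[R'_{i+1}]$. Solve the instances given by all pairs of added classes. Then apply Lemma~\ref{lem:solvable}(b) to the partition of $R_{i+1}$ into $R_i$ and the added classes.

The classes used over all steps partition $V$. So there are at most $n^2$ instances.
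\end{proof}

\subsection{The overall algorithm}

Take $\delta$, $C$ and $n_0$ from Theorem~\ref{thm:structure}, where we may assume $\delta<1$, and put $\varepsilon=\delta/5$. Increase $n_0$ so that $3n^{4\varepsilon}\leq n^\delta$ and $C\log\log n\geq4$ for all $n\geq n_0$.

\begin{algorithm}[ht]
\caption{Computing the isomorphisms between two tournaments.}\label{alg}
\KwIn{Colored tournaments $T$ and $T'$}
\KwOut{The coset $\Iso(T,T')$}
\lIf{the orders differ}{\Return $\emptyset$}
\lIf{$n<n_0$}{\Return the result of exhaustive search}
Set $k=\lceil C\log\log n\rceil$ and $s=n^{1-\varepsilon}$, and compute the types in $T$ and $T'$\;
\lIf{the sets of types differ}{\Return $\emptyset$}
Color all vertices and arcs by their types\;
\uIf{$T$ is not homogeneous}{
Recurse on corresponding color classes and combine by Lemma~\ref{lem:solvable}(b)\;}
\uElseIf{some pair type is disconnected}{
Recurse on all pairs of its components and on the majority quotients, and combine by Lemma~\ref{lem:solvable}(b)\;}
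\Else{
Find a tuple $a$ with $|a|<k$ such that the union of the cells over $a$ of size at most $s$ has $s$-closure $V$\;
\ForEach{tuple $a'$ in $T'$ of the same type as $a$}{
Color the vertices by their types over $a$ and $a'$, and compute the isomorphisms mapping $a$ to $a'$ by Lemma~\ref{lem:closure-iso} and recursion\;}
Form the union of these cosets\;}
\Return the resulting coset\;
\end{algorithm}

\begin{theorem}\label{thm:main}
Given two vertex- and arc-colored tournaments $T$ and $T'$ of order $n$, Algorithm~\ref{alg} computes $\Iso(T,T')$ deterministically in time $n^{O(\log\log n)}$.
\end{theorem}
\begin{proof}
\emph{(Correctness)} The first of the three cases is immediate.

In the second case, homogeneity implies that all components have the same size $b$. It is odd because $n$ is odd. So the number of arcs between two components is odd, and their majority direction defines a tournament on the set of components. This is the majority quotient. Every isomorphism induces an isomorphism of the quotients, so Lemma~\ref{lem:solvable}(b) applies.

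In the third case $T$ is primitive, and we have to show that the tuple $a$ exists. Suppose that it does not. An individualized vertex forms a cell of size one, so by Lemma~\ref{lem:closure}(a) all valencies exceed $s\geq n^{1-\delta}$. By Lemma~\ref{lem:closure}(b), for every tuple of length less than $k$ the cells of size at most $s$ together contain fewer than $3n^{4\varepsilon}\leq n^\delta$ vertices. So $T$ is $(k,\delta)$-gapped, contrary to Theorem~\ref{thm:structure}. Every isomorphism maps $a$ to one of the tuples $a'$, so the union of the computed cosets is $\Iso(T,T')$.

\emph{(Running time)} Let $N$ be the order of the original input, and put $k_N=\lceil C\log\log N\rceil$ and $D=(k_N+1)/\varepsilon$. Apart from its recursive calls, each call takes time $N^{O(k_N)}$. Here we keep generating sets of polynomial size by the Schreier--Sims algorithm. We show by induction that the recursion tree of an instance of order $n$ has at most $n^D$ leaves.

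In the first case, the orders $n_i$ of the subinstances sum to $n$, and $\sum_in_i^D\leq n^D$. In the second case, there are $m\geq3$ components of size $b\geq3$, and $m^2b^D+m^D\leq(mb)^D$. In the third case, there are at most $n^{k-1}\cdot n^2$ subinstances of order at most $n^{1-\varepsilon}$, and
\[n^{k+1}\cdot n^{(1-\varepsilon)D}\leq n^D.\]
The recursion has depth at most $N$. So the total time is $N^{D+O(k_N)}=N^{O(\log\log N)}$.
\end{proof}

The improvement carries over to a parameterized setting. An arc-colored tournament is \emph{$d$-spanning} if its color classes of maximum out-degree at most $d$ together form a strongly connected spanning digraph. Arvind, Ponomarenko and Ryabov~\cite{APR} test isomorphism of such tournaments in time $d^{O(\log d)}n^{O(1)}$.

\begin{corollary}
For $d\geq4$, isomorphism of $d$-spanning tournaments can be decided in time $d^{O(\log\log d)}n^{O(1)}$.
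\end{corollary}
\begin{proof}
By the argument for Lemma~\ref{lem:closure}(a), the $d$-closure of every nonempty set is $V$. Individualize one vertex of $T$, try all $n$ images, and apply Lemma~\ref{lem:closure-iso} with $s=d$. Solve the resulting instances by Theorem~\ref{thm:main}.
\end{proof}

\end{document}
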